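\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\newtheorem{rem}[dfn]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem*{thmI}{Theorem I}
\newtheorem*{thmII}{Theorem II}
\newtheorem{prp}[dfn]{Proposition}
\newtheorem{cor}[dfn]{Corollary}
\newtheorem{lem}[dfn]{Lemma}
\newcommand\al{\alpha}\newcommand\be{\beta}
\newcommand\la{\lambda}\newcommand\La{\Lambda}
\newcommand\C{\mathbb{C}}\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}\newcommand\R{\mathbb{R}}
\newcommand\PP{\mathbb{P}}\newcommand\K{\Bbbk}
\newcommand\g{\mathfrak{g}}\newcommand\mf{\mathfrak}
\newcommand\A{\mathcal{A}}\newcommand\T{\mathcal{T}}
\newcommand\V{\mathcal{V}}\newcommand\F{\mathcal{F}}
\newcommand\lm{\mathsf{l}}\newcommand\rmul{\mathsf{r}}
\DeclareMathOperator{\Frac}{Frac}
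\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}

\title[The quantum Gelfand-Kirillov conjecture]{The quantum Gelfand-Kirillov conjecture for $U_q(\g)$ holds exactly in type $A$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $q\in\C^\times$ not be a root of unity. It is proved that a quantized enveloping algebra $U_q(\g)$, with an arbitrary Cartan lattice, satisfies the quantum Gelfand-Kirillov conjecture if and only if all simple factors of $\g$ have type $A$. In every other case its skew field of fractions is not that of any multiparameter quantum affine space over any field. In type $A$ the skew field is computed for all lattices, extending a theorem of Futorny and Hartwig for $\mf{gl}_n$. It is also proved that the $q$-difference Noether problem for a permutation group has a positive solution exactly when the group is generated by transpositions.
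\end{abstract}

\maketitle

\section{Introduction}

The skew field of fractions of a noncommutative domain plays the role of the function field of a variety, and the Gelfand-Kirillov conjecture is the corresponding rationality problem. It predicts that the enveloping algebra of an algebraic Lie algebra has the same skew field of fractions as a Weyl algebra over a field of rational functions. Gelfand and Kirillov \cite{GK} proved this in type $A$. Premet \cite{Pr} disproved it for simple Lie algebras outside the types $A$, $C$, $G_2$. Recently Gavrish \cite{Ga} showed that among reductive Lie algebras it holds only in type $A$.

This paper settles the quantum version of the problem. Throughout, $q\in\C^\times$ is not a root of unity. A \emph{quantum Weyl field} over a field $\K\supseteq\C$ is the skew field of fractions of an algebra
\begin{equation}\label{eq:qpoly}
\K\langle X_1,\ldots,X_m\mid X_aX_b=q^{s_{ab}}X_bX_a\rangle ,
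\end{equation}
where $(s_{ab})$ is a skew-symmetric integer matrix. An Ore domain satisfies the \emph{quantum Gelfand-Kirillov conjecture} if its skew field of fractions is a quantum Weyl field over a purely transcendental extension of $\C$, see \cite{BG}.

For the nilpotent part $U_q(\mf n)$ the conjecture was established by Alev and Dumas \cite{AD}, Iohara and Malikov \cite{IM}, Joseph \cite{Jo} and Caldero \cite{Ca}, and for the Borel part by Panov \cite{Pa2}. For the whole algebra, Fauquant-Millet \cite{FM} treated $\mf{sl}_n$. Futorny and Hartwig \cite[Theorem~I]{FH} proved that
\begin{equation}\label{eq:FH}
\Frac U_q(\mf{gl}_n)\simeq\Frac\big(\mathcal O_q(\K^2)^{\otimes(n-1)}\otimes\mathcal O_{q^2}(\K^2)^{\otimes(n-1)(n-2)/2}\big),
\end{equation}
where $\K=\C(Z_1,\ldots,Z_n)$ and $\mathcal O_q(\K^2)=\K\langle x,y\mid yx=qxy\rangle$. Hartwig \cite{Ha} extended this to quantum OGZ algebras. To our knowledge, the conjecture had not been decided for $U_q(\g)$ in any other type.

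We work with the algebras $U_q(\g,\La)$ of Section \ref{sec:U}. Here $\g$ is semisimple and the Cartan part is the group algebra of a lattice $\La$ containing the root lattice $Q$. They include the adjoint and simply connected forms, as well as $U_q(\mf{gl}_n)$. Call a skew field \emph{toric} if it is generated by its center and finitely many nonzero elements which commute up to central factors. Every multiparameter quantum affine space has a toric skew field of fractions.

\begin{thmI}
For $U=U_q(\g,\La)$ the following are equivalent.
\begin{enumerate}[{\rm (i)}]
\item $U$ satisfies the quantum Gelfand-Kirillov conjecture.
\item $\Frac U$ is toric.
\item Every simple factor of $\g$ has type $A$.
\end{enumerate}
If these conditions hold and the roots are normalized by $(\al,\al)=2$, then
\begin{equation}\label{eq:main}
\Frac U\simeq\Frac\big(\mathcal O_q(\K^2)^{\otimes s}\otimes\mathcal O_{q^2}(\K^2)^{\otimes(N-s)}\big),\qquad \K=\C(Z_1,\ldots,Z_{\rk\La}),
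\end{equation}
where $N$ is the number of positive roots and $s$ is the rank modulo $2$ of the pairing $\La\times Q\to\Z$.
\end{thmI}

For $\mf{gl}_n$ one has $s=n-1$, which is \eqref{eq:FH}. For $\mf{sl}_n$ with $\La=Q$ one has $s=n-1$ if $n$ is odd and $s=n-2$ if $n$ is even.

Futorny and Hartwig derived \eqref{eq:FH} from the \emph{$q$-difference Noether problem}. It asks whether the invariants of a finite group in $\F_{q,n}=\Frac\mathcal O_q(\C^2)^{\otimes n}$ form a quantum Weyl field. The answer is positive for the classical Weyl groups \cite[Theorem~II]{FH} and for the groups $G(m,p,n)$ \cite{Ha}. Our second result decides it for all groups that permute the tensor factors.

\begin{thmII}
Let $G\subseteq S_n$. If $G$ is generated by transpositions, then $\F_{q,n}^G\simeq\F_{q,n}$. Otherwise $\F_{q,n}^G$ is not toric.
\end{thmII}

Both proofs start from the fact that every valuation of a quantum Weyl field is monomial in every system of $q$-commuting generators. For Theorem~I this allows us to pass from $\Frac U$ to a skew field with two generators, attached to a subdiagram of type $B_2$, $G_2$ or $D_4$. We then specialize $q$ to a root of unity and apply Manin's obstruction to the rationality of a surface.

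Several ingredients come from earlier work. Valuations of generic quantum skew fields were studied by Artamonov \cite{Ar}. Passing by specialization to a commutative rationality problem is Premet's strategy \cite{Pr}. The three subdiagrams are those of Gavrish \cite{Ga}, whose obstruction, an anisotropic quadratic form, is different from ours. The Weyl group actions below are due to Kuroki \cite{Ku} and Hasegawa \cite{Hs}. Embeddings of $U_q(\g)$ into quantum tori are known from cluster theory \cite{SS,Ip,Sh}; we construct the one we need directly. The positive parts of both theorems use the results of \cite{FH}.

\section{Preliminaries}

\subsection{Notation}
The center of $D$ is denoted by $Z(D)$, and $\Ad(f)x=fxf^{-1}$. Except in Section \ref{sec:spec}, valuations are real valued and trivial on $\C^\times$. Nonzero elements $x_1,\ldots,x_m$ of a skew field \emph{$q$-commute} if $x_ax_b\in q^\Z x_bx_a$. Their Laurent monomials satisfy $x^\mu x^\nu=q^{\omega(\mu,\nu)}x^\nu x^\mu$ for an alternating form $\omega$ on $\Z^m$. We call $(\Z^m,\omega)$ the \emph{lattice} of the family. A \emph{quantum torus} is the Laurent version of \eqref{eq:qpoly}.

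\subsection{The algebra $U_q(\g,\La)$}\label{sec:U}
Let $\g$ have Cartan matrix $(a_{ij})$, simple roots $\al_i$, fundamental weights $\varpi_i$, weight lattice $P$ and Weyl group $W$. Put $\rho=\sum\varpi_i$. Fix positive integers $d_i$ such that $(\al_i,\al_j)=d_ia_{ij}$ is symmetric, and put $q_i=q^{d_i}$. Let $\La\supseteq Q$ be a free abelian group of finite rank, with an extension of this form to a pairing $\La\times Q\to\Z$. The algebra $U=U_q(\g,\La)$ is generated by $E_i,F_i$ and the group $\{K_\la\}_{\la\in\La}$, subject to the quantum Serre relations and
\begin{gather*}
\Ad(K_\la)E_i=q^{(\la,\al_i)}E_i,\qquad \Ad(K_\la)F_i=q^{-(\la,\al_i)}F_i,\\
[E_i,F_j]=\delta_{ij}(K_{\al_i}-K_{-\al_i})/(q_i-q_i^{-1}).
\end{gather*}
It is a Noetherian domain with a triangular decomposition $U^-U^0U^+$.

We recall standard facts from \cite[Ch.~1, 3]{Lu} and \cite[Ch.~5, 6 and 8.30]{Ja}. Grade $U^-$ by $|F_i|=\al_i$, and put $\tau_\la(y)=q^{-(\la,|y|)}y$. For $y\in U^-$ one has
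\begin{equation}\label{eq:comm}
(q_i-q_i^{-1})[E_i,y]=\partial_i^+(y)K_{\al_i}-\partial_i^-(y)K_{-\al_i},
\end{equation}
where $\partial_i^\pm(F_j)=\delta_{ij}$ and
\begin{equation}\label{eq:leib}
\partial_i^\pm(xy)=\partial_i^\pm(x)\tau_{\pm\al_i}(y)+x\,\partial_i^\pm(y).
\end{equation}
There is a nondegenerate symmetric form on $U^-$, for which distinct degrees are orthogonal, such that $\langle1,1\rangle=1$ and
\begin{equation}\label{eq:form}
\langle yF_i,x\rangle=\langle y,\partial_i^-x\rangle,\qquad
\langle F_iy,x\rangle=\langle y,\tau_{-\al_i}\partial_i^+x\rangle .
\end{equation}

Let $L$ be the field of fractions of the group algebra of $\La_\Q=\La\otimes\Q$, whose basis we write as $\ell^\la$. The group $W$ acts on $L$ through $s_i\la=\la-(\la,\al_i)\al_i/d_i$. Choose a character $\chi$ of $\La_\Q$ with $\chi(\al_i)=q_i^{-1}$. Let $\V=L\otimes U^-$ be the Verma module on whose generator $1$ the element $K_\la$ acts by $\chi(\la)\ell^\la$. Put
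\[\La_0=\{\la\in\La\mid(\la,\al_i)\in2d_i\Z\text{ for all }i\}.\]

\begin{lem}\label{lem:HC}
Every element of $\C[\La_0]^W$ is the scalar by which some element of $Z(U)$ acts on $\V$.
\end{lem}
\begin{proof}
For $\La=P$ this is the quantum Harish-Chandra theorem, see \cite[Ch.~3]{VY}. In general, $\la\in\La_0$ equals $2\mu+\zeta$ with $\mu\in P$ and $(\zeta,Q)=0$. Since $K_\zeta$ is central, the orbit sum of $\ell^\la$ comes from the center of $U_q(\g,\La+P)$. This algebra is graded by $(\La+P)/\La$, with $U$ in degree zero. Take the degree zero component of the central element.
\end{proof}

\subsection{Quantum Weyl fields and valuations}

\begin{dfn}
A \emph{chart} of a skew field $D$ is a finite $q$-commuting family which generates $D$ over $Z(D)$ and whose lattice is nondegenerate.
\end{dfn}

If any finite $q$-commuting family generates $D$ over $Z(D)$, then suitable monomials in it form a chart. Indeed, the radical of $\omega$ is a direct summand which gives central monomials, and one takes a basis of a complement.

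\begin{lem}\label{lem:mono}
Let $x$ be a chart of $D$ and $v$ a valuation of $D$. For $a_\mu\in Z(D)$,
\[v\Big(\sum_\mu a_\mu x^\mu\Big)=\min_\mu v(a_\mu x^\mu).\]
Hence $v$ is determined by its values on $Z(D)$ and on the chart, and $D$ is a quantum Weyl field over $Z(D)$.
\end{lem}
\begin{proof}
Let $f$ be a counterexample with the fewest terms. All its terms have the same value $\gamma<v(f)$, and there are at least two, with exponents $\mu\ne\nu$. Choose $\eta$ with $\omega(\eta,\mu)\neq\omega(\eta,\nu)$. Then $\Ad(x^\eta)f-q^{\omega(\eta,\mu)}f$ is a shorter nonempty sum of terms of value $\gamma$, and its value exceeds $\gamma$. This is a contradiction. For the trivial valuation the formula says that the $x^\mu$ are linearly independent over $Z(D)$.
\end{proof}

Let $A$ be an Ore domain graded by $\R$. The lowest degree defines a valuation $v$ of $\Frac A$. The lowest homogeneous component extends to a multiplicative map $\ini(ab^{-1})=\ini(a)\ini(b)^{-1}$, whose values we call \emph{homogeneous fractions}. Their span in $\Frac A$ is the associated graded ring of $v$. In particular, if $v(\sum c_k)=\min v(c_k)$, then $\ini(\sum c_k)$ is the sum of the $\ini(c_k)$ of least degree. Also, an automorphism $s$ preserving $v$ induces an automorphism $\bar s$ of $\Frac A$ with $\bar s\circ\ini=\ini\circ s$.

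\begin{lem}\label{lem:in}
Suppose that $D=\Frac A$ has a chart $x$. Let $H$ be the group generated by $\ini(Z(D)^\times)$ and the $\ini(x_a)$. Then $\ini(Z(D)^\times)$ is central, and every homogeneous fraction has the form $fg^{-1}$, where each of $f,g$ is a sum of elements of $H$ of a single degree.
\end{lem}
\begin{proof}
The first claim holds because $\ini$ is multiplicative. For the second, write the given element as a quotient of Laurent polynomials in $x$, and apply $\ini$ using Lemma \ref{lem:mono}.
\end{proof}

Part (c) of the next statement goes back to Panov \cite{Pa1}.

\begin{cor}\label{cor:torus}
Let $A$ be a quantum torus over $\K$ with nondegenerate lattice $M$.
\begin{enumerate}[{\rm (a)}]
\item The center of $\Frac A$ is $\K$.
\item If $xy=cyx\ne0$ in $\Frac A$ with $c\in\K$, then $c\in q^\Z$.
\item The lattice of every chart of $\Frac A$ is isometric to $M$.
\end{enumerate}
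\end{cor}
\begin{proof}
Grade $A$ by an injective homomorphism $M\to\R$. The homogeneous fractions are then the $\K^\times$-multiples of monomials, and (b) follows by applying $\ini$. If $a\neq0$ is central, then $\ini(a)\in\K$, so $v(a)=0$. The central element $a-\ini(a)$ has positive value and hence vanishes. This proves (a). For (c), the map $\ini$ gives a form-preserving map from the lattice of the chart to $M$. It is injective by nondegeneracy and surjective by Lemma \ref{lem:in}.
\end{proof}

\section{The $q$-difference Noether problem for permutation groups}

\begin{proof}[Proof of Theorem II]
A group generated by transpositions is the product of the symmetric groups of its orbits. The first claim thus follows from the isomorphisms $\F_{q,m}^{S_m}\simeq\F_{q,m}$ of \cite[Theorem~II]{FH}.

Suppose now that $D=\F_{q,n}^G$ is toric. Let $M=\Z^{2n}$ be the standard lattice of $\F_{q,n}$. For $\mu\in M$, let $o_\mu\in D$ be the orbit sum of the corresponding monomial. Each $v\in V=\operatorname{Hom}(M,\R)$ defines a grading, and so a valuation, with
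\begin{equation}\label{eq:supp}
v(o_\mu)=\min_{g\in G}v(g\mu).
\end{equation}
For an injective $v$, the exponents of the $\ini(o_\mu)$ include all lattice points of an open cone. The proof of Corollary \ref{cor:torus} therefore applies to $D$. It shows that $Z(D)=\C$, that $D$ has a chart $x$, and, by Lemma \ref{lem:mono}, that this chart has $2n$ elements.

Define $\Phi:V\to\R^{2n}$ by $\Phi(v)=(v(x_a))_a$. This map is continuous, piecewise linear, positively homogeneous and $G$-invariant. By Lemma \ref{lem:mono}, $\Phi(v)$ determines $v|_D$. By \eqref{eq:supp} it then determines the convex hull of $Gv$, whose vertex set is $Gv$. So the nonempty fibers of $\Phi$ are the $G$-orbits. In particular $\Phi^{-1}(0)=\{0\}$, and $\Phi$ is proper.

Let $V^\circ\subseteq V$ be the complement of the fixed spaces of all elements of $G$ other than the identity and the transpositions. These spaces have codimension at least $4$. Hence $V^\circ$ is connected, and $\Sigma=\Phi(V\setminus V^\circ)$ is a finite union of closed polyhedra of codimension at least $4$. Thus $\R^{2n}\setminus\Sigma$ is connected and simply connected.

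A nontrivial stabilizer of a point of $V^\circ$ is generated by one transposition. Near such a point $V^\circ/G$ looks like $\R^{2n-2}\times(\R^2/\pm1)$, so $V^\circ/G$ is a topological manifold. The injection $V^\circ/G\to\R^{2n}\setminus\Sigma$ is open by invariance of domain and has closed image by properness. It is therefore a homeomorphism.

Let $G_0$ be the normal subgroup generated by the transpositions in $G$. Then $G/G_0$ acts freely on the connected manifold $V^\circ/G_0$, with simply connected quotient. Hence $G=G_0$.
\end{proof}

\section{A $q$-difference Noether problem in types $B_2$, $G_2$ and $D_4$}\label{sec:core}

Every connected Dynkin diagram not of type $A$ contains a subdiagram $J$ of type $B_2$, $G_2$ or $D_4$. Fix such a $J$. Label its long or trivalent vertex by $0$, and its other vertices by $1$ or by $1,2,3$. In this section $j$ runs through $J\setminus\{0\}$. Define integers $e,n,h$ and a field $F$ by the following table, where $b_2,b_3,g$ are indeterminates.
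\[
\begin{array}{c|cccc}
J&e&n&h&F\\\hline
B_2&2&1&4&L(g)\\
G_2&1&3&6&L\\
D_4&1&1&6&L(b_2,b_3)
\end{array}
\]
Thus $a_{0j}=-1$, $a_{j0}=-en$, $q_0=q_j^{en}$, and $h$ is the Coxeter number. Put $b_1=1$ and
\begin{gather}
B=\Frac F\langle X,Y\mid XY=q_1^{-2n}YX\rangle,\nonumber\\
y_0=\ell^{-2\varpi_0}X^e,\qquad y_j=\ell^{-2\varpi_j}b_jY.\label{eq:y}
\end{gather}
Extend the reflections $s_0,s_j$ from $L$ to $F$ by fixing $b_2,b_3,g$. Extend them further to automorphisms $\sigma_0,\sigma_j$ of $B$ by
\begin{equation}\label{eq:action}
\begin{aligned}
\sigma_0(X)&=X,&\sigma_0(Y)&=\frac{1+q_0^2y_0}{1+q_0^2\ell^{2\al_0}y_0}\,Y,\\
\sigma_j(Y)&=Y,&\sigma_j(X)&=\prod_{k=0}^{n-1}\frac{1+q_j^{2k}\ell^{-2\al_j}y_j^{-1}}{1+q_j^{2k}y_j^{-1}}\;X.
\end{aligned}
\end{equation}
In type $B_2$, let $\pi$ be the automorphism which sends $g$ to $-g$ and $X$ to $-X$, and fixes $L$ and $Y$. In the other types put $\pi=1$. Let $\Gamma$ be the group generated by $\sigma_0$, the $\sigma_j$ and $\pi$.

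\begin{thm}\label{thm:core}
No chart of $B$ consists of $\Gamma$-invariant elements.
\end{thm}

Suppose that such a chart exists. By Corollary \ref{cor:torus} it is a pair $x_1,x_2$ with $x_1x_2=q^mx_2x_1$ and $m\ne0$, which generates $B$ over $F$. The next two subsections derive a contradiction.

\subsection{Specialization to a root of unity}\label{sec:spec}
Write $X$ and $Y$ as quotients of Laurent polynomials in $x_1,x_2$ over $F$. Consider the finite set consisting of these four Laurent polynomials, their nonzero coefficients, and $x_1,x_2$. Write each of its elements as a quotient of $\C$-linear combinations of monomials in $\ell^\la,b_j,g,X,Y$. Let $R\subseteq\C$ be the ring generated by the nonzero complex coefficients that occur, by $2$, $q$ and $q-1$, and by the inverses of all these numbers.

In a finitely generated domain of characteristic zero, the equation $u+u'=1$ has only finitely many solutions in units \cite{La}. So there is a prime $p\nmid6d_1m$ for which $1-q^p$ is not a unit of $R$. Choose a valuation ring of $\C$ which contains $R$ and has $1-q^p$ in its maximal ideal. Its residue field $\kappa$ is algebraically closed of characteristic different from $2$, and $q$ has order $p$ in $\kappa^\times$.

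Extend this valuation to $B$ by giving a linear combination of monomials the least value of its coefficients. The residue fields $F_\kappa\subseteq B_\kappa$ are defined like $F\subseteq B$, with $\kappa$ in place of $\C$. All factors in \eqref{eq:action} have value zero. So $\Gamma$ preserves the valuation and acts on $B_\kappa$ by the same formulas. By the choice of $R$, the residues $\bar x_1,\bar x_2$ are nonzero and generate $B_\kappa$ over $F_\kappa$.

Put $x=X^p$ and $y=Y^p$. Then $B_\kappa$ has dimension $p^2$ over its center $F_\kappa(x,y)$. It has dimension at most $p^2$ over the central subfield $F_\kappa(\bar x_1^p,\bar x_2^p)$. Hence
\begin{equation}\label{eq:rat}
F_\kappa(x,y)=F_\kappa(\bar x_1^p,\bar x_2^p),\qquad\text{where $\bar x_1^p,\bar x_2^p$ are $\Gamma$-invariant.}
\end{equation}

Put $a=\ell^{2p\varpi_0/e}$ and $a_j=\ell^{2p\varpi_j}b_j^{-p}$, and let
\[a'=\sigma_0(a)=a\ell^{-2p\al_0/e},\qquad a_j'=\sigma_j(a_j)=a_j\ell^{-2p\al_j}.\]
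Raise \eqref{eq:action} to the power $p$, using $\prod_{k=0}^{p-1}(1+\epsilon^kt)=1+t^p$ for a primitive $p$-th root of unity $\epsilon$. We find that $\sigma_0$ fixes $x$, that $\sigma_j$ fixes $y$, and that
\begin{equation}\label{eq:classical}
\sigma_0(y)=y\,\frac{1+(x/a)^e}{1+(x/a')^e},\qquad
\sigma_j(x)=x\Big(\frac{y+a_j'}{y+a_j}\Big)^n .
\end{equation}
These maps are involutions. In type $B_2$ we also have $\pi(x)=-x$ and $\pi(y)=y$.

\subsection{The surface}
Consider the following points of $\PP^1\times\PP^1$ over $F_\kappa$, where $\zeta^e=-1$:
\[P_\zeta=(\zeta a,\infty),\quad P'_\zeta=(\zeta a',0),\quad Q_j=(0,-a_j),\quad Q_j'=(\infty,-a_j').\]
Blow up $P_\zeta$ and $P'_\zeta$ once. Blow up $n$ times over $Q_j$ and over $Q_j'$, each time on the strict transform of the line $x=0$, respectively $x=\infty$. Call the resulting surface $S$.

Let $H_x,H_y\in\Pic S$ be the classes of the fibers of $x$ and $y$. Let $\varepsilon_\zeta,\varepsilon'_\zeta,\varepsilon_j,\varepsilon_j'$ be the sums of the total exceptional classes over the respective points. Put
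\[\be_\zeta=H_x-\varepsilon_\zeta-\varepsilon'_\zeta,\qquad \be_0=\sum_\zeta\be_\zeta,\qquad \be_j=nH_y-\varepsilon_j-\varepsilon'_j .\]

\begin{lem}\label{lem:pic}
The group $\Gamma$ acts on $S$ by semilinear automorphisms, and
\begin{gather*}
\sigma_0\be_\zeta=-\be_\zeta,\qquad\sigma_0\be_j=\be_j+n\be_0,\\
\sigma_j\be_j=-\be_j,\qquad\sigma_j\be_\zeta=\be_\zeta+\be_j,\qquad\sigma_j\be_k=\be_k\quad(k\in J\setminus\{0,j\}).
\end{gather*}
In type $B_2$ one has $\pi\be_\zeta=\be_{-\zeta}$ and $\pi\be_1=\be_1$.
\end{lem}
\begin{proof}
The map $\sigma_0$ is regular along the lines $x=0$ and $x=\infty$ and preserves them. On the first it fixes $y/a_j$. On the second it fixes $y/a_j'$, because both $y$ and $a_j'$ are multiplied by $\ell^{-2p\al_0}$. So it lifts to the blow-ups over $Q_j,Q_j'$ and fixes $\varepsilon_j,\varepsilon'_j$.

Away from these lines, $(x,\sigma_0(y))$ performs the elementary transformations of the ruling $x$ at $P_\zeta$ and $P_\zeta'$. It contracts the strict transforms of the fibers $x=\zeta a'$ and $x=\zeta a$ to $(\zeta a',\infty)$ and $(\zeta a,0)$. These points are the conjugates of $P_\zeta$ and $P'_\zeta$ under $\sigma_0|_{F_\kappa}$. Hence $\sigma_0$ is an automorphism of $S$. It fixes $H_x$, and
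\[\varepsilon_\zeta\mapsto H_x-\varepsilon'_\zeta,\qquad\varepsilon'_\zeta\mapsto H_x-\varepsilon_\zeta,\qquad H_y\mapsto H_y+\be_0 .\]

Likewise $\sigma_j$ fixes $x/a$ on the line $y=\infty$. It fixes $x/a'$ on the line $y=0$, where both $x$ and $a'$ are multiplied by $\ell^{-2pn\al_j}$. It also fixes $a_k,a_k'$ for $k\ne j$. So it lifts over $P_\zeta,P'_\zeta,Q_k,Q'_k$ and fixes the corresponding classes.

Put $\eta=y+a_j$. The fiber $\eta=0$ of $S$ is a chain of $n+1$ curves with coordinates $x,x/\eta,\ldots,x/\eta^n$, and $\sigma_j(x)$ is a unit times $x/\eta^n$. Thus $(\sigma_j(x),y)$ contracts this chain from its other end, and exhibits it as the $n$-fold blow-up over $(\infty,-a_j)$, the conjugate of $Q_j'$. The fiber $y=-a_j'$ is treated in the same way. Hence $\sigma_j$ is an automorphism of $S$.

The base ideal of the pencil $\sigma_j(x)$ is $(x,\eta^n)$ at $Q_j$, and has the same form at $Q_j'$. Therefore $\sigma_jH_x=H_x+\be_j$, and $\sigma_j^2=1$ gives $\sigma_j\be_j=-\be_j$. The remaining formulas follow at once, and the statement on $\pi$ is clear.
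\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:core}]
Put $\sigma=(\sigma_0\prod_j\sigma_j)^{h/2}\pi$. On $L$ it acts as the longest element of the Weyl group of $J$, so it restricts to a nontrivial involution of $F_\kappa$. By Lemma \ref{lem:pic}, the classes $\be_0,\be_j$ span the reflection representation of this Weyl group, on which the longest element is $-1$. In type $B_2$, the class $\be_\zeta-\be_{-\zeta}$ is negated by $\sigma_0$ and $\pi$ and fixed by $\sigma_1$, so it is negated by $\sigma$. In all cases
\begin{equation}\label{eq:odd}
\sigma\be_\zeta=-\be_\zeta,\qquad\sigma\be_1=-\be_1,\qquad\be_\zeta\cdot\be_1=n\ \text{ is odd}.
\end{equation}

By \eqref{eq:rat}, $\sigma$ is an involution of $S$. So $S$ descends to a smooth projective surface over $k=F_\kappa^\sigma$, with function field $k(\bar x_1^p,\bar x_2^p)$. For a smooth projective $k$-rational surface, the first Galois cohomology of the Picard group over a separable closure vanishes (\cite{Ma}; see \cite[Appendix~2.A]{CS} for arbitrary fields). That Picard group equals $\Pic S$, since we blew up only rational points. Hence $H^1(\langle\sigma\rangle,\Pic S)=0$, and $\be_\zeta=\gamma-\sigma\gamma$ for some $\gamma\in\Pic S$. But then
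\[\be_\zeta\cdot\be_1=\gamma\cdot\be_1-\gamma\cdot\sigma\be_1=2\,\gamma\cdot\be_1,\]
which contradicts \eqref{eq:odd}.
\end{proof}

\section{Reduction via Verma modules}\label{sec:red}

In this section $\g$ is arbitrary.

\subsection{Feigin's homomorphism}
Let $\mathbf i=(i_1,\ldots,i_m)$ be a reduced word for $w\in W$. Let $\A_{\mathbf i}$ be the quantum torus over $\C$ with generators $t_1,\ldots,t_m$ and relations $t_lt_k=q^{(\al_{i_k},\al_{i_l})}t_kt_l$ for $k<l$. Feigin's homomorphism is
\[\psi_{\mathbf i}:U^-\to\A_{\mathbf i},\qquad F_i\mapsto\sum_{i_k=i}t_k .\]
Let $V(\rho)$ be the simple $U_q(\g,Q)$-module with highest weight vector $b$ of weight $\rho$, and choose extremal vectors $b_{w\rho}$. Define $z_w\in U^-$ by requiring that $\langle z_w,y\rangle$ be the coefficient of $b_{w\rho}$ in $yb$. Put $z=z_{w_0}$, where $w_0$ is the longest element.

\begin{prp}\label{prp:feigin}
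The image of $\psi_{\mathbf i}$ generates $\Frac\A_{\mathbf i}$, and $\psi_{\mathbf i}(z_w)$ is a nonzero multiple of a monomial. If $w=w_0$, then $\psi_{\mathbf i}$ is injective. The element $z$ is central in $U^-$.
\end{prp}

Over $\C(q)$ this is known, see \cite{Jo,Be}. The Appendix recalls the argument, which works for our $q$.

\subsection{Realization of $U$ in a quantum torus}
Fix a reduced word $(i_1,\ldots,i_N)$ for $w_0$ and regard $U^-$ as a subalgebra of $\A=\A_{\mathbf i}$. Write $t^at^c=q^{\Omega(a,c)}t^ct^a$ and $|a|=\sum a_k\al_{i_k}$. Let $\lm(y)$ and $\rmul(y)$ denote left and right multiplication by $y$.

Let $\T_\C$ be the algebra of operators on $\A$ generated by the $\lm(t_k)^{\pm1}$, $\rmul(t_k)^{\pm1}$ and $\tau_\la$. Let $\Delta\subseteq(\Z^N)^*$ be the group generated by the functionals $\Omega(a,\cdot)$ and $(\la,|\cdot|)$. For $\delta\in\Delta$ put $\theta_\delta(t^c)=q^{\delta(c)}t^c$. The operators $\lm(t^a)\theta_\delta$ form a basis of $\T_\C$. So $\T_\C$ is a quantum torus with lattice $M=\Z^N\oplus\Delta$ and form
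\[\omega\big((a,\delta),(a',\delta')\big)=\Omega(a,a')+\delta(a')-\delta'(a).\]
For the $k$-th basis vector $e_k$ of $\Z^N$ we have
\begin{equation}\label{eq:tri}
\Omega(e_k,c)+(\al_{i_k},|c|)=2d_{i_k}c_k+2\sum_{l<k}(\al_{i_l},\al_{i_k})c_l .
\end{equation}
Hence $\Delta$ has finite index in $(\Z^N)^*$, and $\omega$ is nondegenerate. Put $\T=L\otimes\T_\C$ and $\F=\Frac\T$. By Corollary \ref{cor:torus}, $Z(\F)=L$.

\begin{prp}\label{prp:embed}
The action of $U$ on $\V\subseteq L\otimes\A$ comes from an embedding $U\subseteq\T$. The skew field $\F$ is generated by $L$ and $U$.
\end{prp}
\begin{proof}
We first show that an element $T=\sum c_{a,\delta}\lm(t^a)\theta_\delta$ of $\T$ which kills $\V$ is zero. Order the group $\Z^N$, and suppose that $a$ is the least exponent occurring in $T$. If $c$ is the least exponent of a nonzero $y\in U^-$, then $Ty=0$ gives $\sum_\delta c_{a,\delta}q^{\delta(c)}=0$. These exponents $c$ form a monoid which generates $\Z^N$, by Proposition \ref{prp:feigin}. Distinct characters of a monoid are linearly independent, so all $c_{a,\delta}$ vanish, a contradiction.

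Apply \eqref{eq:leib} to $zy=yz$. Since $|z|=2\rho$, we get the identity of operators on $\V$
\[(1-q_i^{\mp2})\,\lm(z)\,\partial_i^\pm=\rmul(\partial_i^\pm z)-\lm(\partial_i^\pm z)\,\tau_{\pm\al_i}.\]
As $\lm(z)$ is a unit of $\T_\C$, we may regard $\partial_i^\pm$ as an element of $\T_\C$. By \eqref{eq:comm}, the generators of $U$ act on $\V$ as
\begin{equation}\label{eq:gens}
F_i=\lm(F_i),\qquad K_\la=\chi(\la)\ell^\la\tau_\la,\qquad
E_i=\frac{q_i^{-1}\ell^{\al_i}\partial_i^+-q_i\ell^{-\al_i}\partial_i^-}{q_i-q_i^{-1}} .
\end{equation}
By the first paragraph, these formulas define a homomorphism $U\to\T$.

By Lemma \ref{lem:HC}, some central $C\in U_q(\g,Q)$ acts on $\V$ by $\sum_w\ell^{2w\rho}$. If the highest weight is shifted by $\nu\in P$, then $C$ acts by
\[C(\nu)=\sum_{w\in W}q^{(2w\rho,\nu)}\ell^{2w\rho}.\]
These scalars are pairwise distinct. So $\V$ has no singular vectors outside $L\cdot1$, and the action pairs $L\otimes U^+_\nu$ perfectly with the part $\V_\nu$ of degree $\nu$. Expand a nonzero $u\in U$ in the triangular decomposition, and let $\nu$ be a minimal weight of its $U^+$-factors. Then $u\V_\nu\ne0$. Thus $U\to\T$ is injective.

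Let $\F'$ be the skew subfield generated by $L$ and $U$. It contains the $\tau_\la$, and by Proposition \ref{prp:feigin} the $\lm(t_k)$. Make $V(\rho)\otimes\V$ a $U_q(\g,Q)$-module by the coproduct with $F_i\mapsto F_i\otimes K_{-\al_i}+1\otimes F_i$. The submodule generated by $b\otimes1$ consists of the vectors
\begin{equation}\label{eq:sub}
y(b\otimes1)=b\otimes y+\sum_iF_ib\otimes q_i\ell^{-\al_i}\partial_i^-(y)+\cdots,\qquad y\in L\otimes U^-,
\end{equation}
where the omitted terms involve lower weights of $V(\rho)$. The quotient is filtered by Verma modules whose shifts are the weights $\nu\ne\rho$ of $V(\rho)$. Hence
\[\Pi=\prod_{\nu\ne\rho}\big(C-C(\nu)\big)^{\dim V(\rho)_\nu}\]
maps $V(\rho)\otimes\V$ into the submodule \eqref{eq:sub}, and $\Pi(b\otimes1)\neq0$.

Write $\Pi(b\otimes y)=b\otimes\Pi_by+\sum_iF_ib\otimes\Pi_iy+\cdots$. The operators $\Pi_b,\Pi_i$ lie in $LU$, and $\Pi_b\ne0$. By \eqref{eq:sub}, $\Pi_i=q_i\ell^{-\al_i}\partial_i^-\Pi_b$. Therefore $\partial_i^-\in\F'$.

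Finally, \eqref{eq:leib} says that
\begin{equation}\label{eq:dr}
\partial_i^\pm\,\rmul(y)=\rmul(\tau_{\pm\al_i}y)\,\partial_i^\pm+\rmul(\partial_i^\pm y).
\end{equation}
So the set of homogeneous $y$ with $\rmul(y)\in\F'$ is stable under all $\partial_i^-$. It contains $z$, since $\rmul(z)=\lm(z)$. For each $j$ the lowest weight vector of $V(\rho)$ lies in $F_jV(\rho)$. Hence $\langle z,F_jF_{j_2}\cdots F_{j_k}\rangle\ne0$ for some word. By \eqref{eq:form}, $\partial^-_{j_2}\cdots\partial^-_{j_k}z$ is then a nonzero multiple of $F_j$. Thus $\F'$ contains all $\rmul(F_j)$, and so all $\rmul(t_k)$.
\end{proof}

\subsection{The Weyl group}
The following construction is Kuroki's \cite{Ku}. Let $\mathcal P$ be a quantum torus over $\C$ and $0\ne f\in\Frac\mathcal P$. Suppose that the eigenvectors of $\Ad f$ with eigenvalues in $q^\Z$ generate $\Frac\mathcal P$. Their span is a $\Z$-graded division ring, hence an Ore domain. So there is a unique automorphism $s_{i,f}$ of $\Frac(L\otimes\mathcal P)$ which acts on $L$ by $s_i$ and satisfies
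\begin{equation}\label{eq:sif}
s_{i,f}(x)=\ell^{m\al_i/d_i}x\qquad\text{whenever $x\in\Frac\mathcal P$ and $\Ad(f)x=q^mx$.}
\end{equation}

If nonzero elements $f_i\in\Frac\mathcal P$ satisfy the quantum Serre relations, then for $i\ne j$
\[\prod_{k=0}^{-a_{ij}}\big(\Ad f_i-q_i^{a_{ij}+2k}\big)f_j=0 .\]
Thus $f_j$ is a sum of eigenvectors of $\Ad f_i$. Whenever $s_{i,f_i}$ is defined, interpolation gives
\begin{equation}\label{eq:interp}
s_{i,f_i}(f_j)=R_{ij}(\Ad f_i)f_j ,
\end{equation}
where the polynomial $R_{ij}$ over $L$ depends only on $i$ and $j$, and $R_{ii}=1$.

Now $\Frac\T_\C$ is generated by the $\lm(t_k)$, $\tau_\la$ and $\rmul(F_j)$. Hence $\hat s_i=s_{i,\rmul(F_i)}$ is a well-defined automorphism of $\F$.

\begin{prp}\label{prp:fix}
Each $\hat s_i$ fixes $U$ pointwise.
\end{prp}
\begin{proof}
Put $f=\rmul(F_i)$. The elements $\lm(F_j)$ and $\tau_\la$ are eigenvectors of $\Ad f$ with eigenvalues $1$ and $q^{(\la,\al_i)}$. By \eqref{eq:dr}, so is $\partial_j^\pm$ for $j\ne i$, with eigenvalue $q^{\pm(\al_j,\al_i)}$. By \eqref{eq:gens}, $\hat s_i$ therefore fixes all $F_j$, all $K_\la$, and $E_j$ for $j\neq i$.

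By \eqref{eq:dr} again, $D^\pm=\partial_i^\pm-(1-q_i^{\mp2})^{-1}f^{-1}$ has eigenvalue $q_i^{\pm2}$. Each of the three terms in
\[(q_i-q_i^{-1})E_i=q_i^{-1}\ell^{\al_i}D^+-q_i\ell^{-\al_i}D^-+\frac{\ell^{\al_i}+\ell^{-\al_i}}{q_i-q_i^{-1}}\,f^{-1}\]
is thus fixed by $\hat s_i$.
\end{proof}

\subsection{The center of $\Frac U$}

\begin{prp}\label{prp:center}
The center of $\Frac U$ is $\C(\La_0)^W\subseteq L$. It is purely transcendental over $\C$ of degree $\rk\La$.
\end{prp}
\begin{proof}
Denote the center by $Z$. Lemma \ref{lem:HC} gives $\C(\La_0)^W\subseteq Z$, and Propositions \ref{prp:embed} and \ref{prp:fix} give $Z\subseteq L^W$.

A character $\vartheta$ of $\La_\Q$ acts on $\F$ by $\ell^\la\mapsto\vartheta(\la)\ell^\la$, fixing $\T_\C$. If $\vartheta$ is trivial on $\La$, it fixes $U$. Hence $Z\subseteq\C(\La)$. If $\vartheta$ is trivial on $2Q$, it rescales the generators \eqref{eq:gens} and so preserves $Z$. Then $Z$ is fixed by $\vartheta^{-1}s_i\vartheta s_i$, which multiplies $\ell^\la$, $\la\in\La$, by $\vartheta(\al_i/d_i)^{-(\la,\al_i)}$. Here $\vartheta(\al_i/d_i)$ can be any root of unity of order $2d_i$. Therefore $Z\subseteq\C(\La_0)$.

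Rationality is due to Farkas \cite{Fa}, and can be seen as follows. Let $o_i$ be the orbit sum of $\ell^{2\varpi_i}$. Write a dominant $\la\in\La_0$ as $\zeta+2\sum n_i\varpi_i$ with $(\zeta,Q)=0$. By triangularity, the products $\ell^\zeta\prod o_i^{n_i}$ form a basis of $\C[\La_0]^W$. So this ring is the algebra of the monoid of dominant elements, and that monoid generates $\La_0$.
\end{proof}

\section{Proof of Theorem I}

The implication (i)$\Rightarrow$(ii) is trivial.

\subsection{Failure outside type $A$}
Suppose that $\Frac U$ is toric and that $\g$ has a factor not of type $A$. By Proposition \ref{prp:embed} and Corollary \ref{cor:torus}(b), $\F$ is generated over $L$ by a finite $q$-commuting family in $\Frac U$. By Proposition \ref{prp:fix}, $\F$ thus has a chart $x$ fixed by all $\hat s_i$.

Take $J$ as in Section \ref{sec:core}, and let $j$ again run through $J\setminus\{0\}$. The word $(0,1,0,1)$, respectively $(0,1,2,3,0,1,2,3)$, is reduced. We carry out Section \ref{sec:red} with a reduced word for $w_0$ that begins with it. For $i\in J$, let $u_i$ and $u_i'$ be the operators $\rmul(t_k)$ for the first and second occurrence of $i$. Put
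\[y_i=u_i^{-1}u_i',\qquad f_i=u_i+u_i'.\]
Let $M_0\subseteq M$ be spanned by the exponents of the $y_i$, together with that of $u_1'$ in type $B_2$. The exponents of the $\rmul(t_k)$ are part of a basis of $M$. So there is a homomorphism $M\to\R$ with kernel $M_0$ for which each $\rmul(t_k)$ with $k>2|J|$ has larger degree than all the $u_i$. Grade $\T$ by it, with $L$ in degree zero, and let $v$ be the resulting valuation. Then $\ini(\rmul(F_i))=f_i$ for $i\in J$.

The valuations $v$ and $v\circ\hat s_i$ agree on $L$ and on $x$. By Lemma \ref{lem:mono} they are equal. So $\hat s_i$ induces an automorphism $\bar s_i$ which fixes all $\ini(x_a)$. The homogeneous fractions of degree zero form, with $0$, the skew field $B_0$ generated by $L$ and the monomials of $M_0$. By Lemma \ref{lem:in}, $B_0$ is also generated by $L$ and the monomials of degree zero in the $\ini(x_a)$. Hence
\begin{equation}\label{eq:B0}
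\text{$B_0$ has a chart fixed by all $\bar s_i$, $i\in J$.}
\end{equation}

We now compute $\bar s_i$. Apply $\ini$ to \eqref{eq:interp} for the elements $\rmul(F_k)$, $k\in J$. The left side and all nonzero terms on the right have the same value. So $\bar s_i(f_k)=R_{ik}(\Ad f_i)f_k$. By Proposition \ref{prp:feigin} for the initial word, the $f_k$ generate the same skew field as the $u_k,u_k'$, and they satisfy the Serre relations. On this skew field $\bar s_i$ therefore agrees with $s_{i,f_i}$, and it can be found from \eqref{eq:sif}.

For $k<l$ we have $\rmul(t_k)\rmul(t_l)=q^{(\al_{i_k},\al_{i_l})}\rmul(t_l)\rmul(t_k)$. It follows that
\begin{gather*}
\Ad(u_i)y_i=\Ad(u_i')y_i=q_i^2y_i,\qquad y_0y_j=q_0^{-2}y_jy_0,\\
[u_0,y_j]=[u_j',y_0]=0 .
\end{gather*}
Variables attached to distinct nonzero vertices commute. Thus $\bar s_i(y_i)=\ell^{2\al_i}y_i$, and $\bar s_j$ fixes $y_k$ for $k\ne0,j$. Writing $f_0=u_0(1+y_0)$ and $f_j=u_j'(1+y_j^{-1})$, we also obtain
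\begin{equation}\label{eq:eigen}
\big[f_0,\,(1+q_0^2y_0)y_j\big]=0,\qquad
\Big[f_j,\,\prod_{k=0}^{en-1}(1+q_j^{2k}y_j^{-1})^{-1}\cdot y_0\Big]=0 .
\end{equation}
So the second entries of these brackets are fixed by $\bar s_0$ and $\bar s_j$ respectively.

In types $G_2$ and $D_4$, define $X,Y,b_j$ by \eqref{eq:y}. This identifies $B_0$ with $B$, and \eqref{eq:eigen} shows that $\bar s_i=\sigma_i$.

In type $B_2$, the element $y_0u_1'^{\,2}$ commutes with $u_0,u_1,u_0',u_1'$. So it is fixed by $\bar s_0$ and $\bar s_1$, and it generates $Z(B_0)$ over $L$. Adjoin a central square root $g$ of it, fixed by $\bar s_0$ and $\bar s_1$, and put
\[X=\ell^{\varpi_0}g\,u_1'^{\,-1},\qquad Y=\ell^{2\varpi_1}y_1 .\]
Then \eqref{eq:y} holds, $B_0(g)=B$, and $\pi$ fixes $B_0$. We have $\Ad(f_0)u_1'=q_0^{-1}u_1'$, so $\bar s_0$ fixes $X$. Also $\bar s_1$ fixes $f_1^{-1}=(1+y_1^{-1})^{-1}u_1'^{\,-1}$, and hence $(1+y_1^{-1})^{-1}X$. Together with \eqref{eq:eigen}, this again gives $\bar s_i=\sigma_i$.

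In each case \eqref{eq:B0} provides a $\Gamma$-invariant chart of $B$, contrary to Theorem \ref{thm:core}. This proves (ii)$\Rightarrow$(iii).

\subsection{Type $A$}
Assume (iii). Consider a simple factor $\mf{sl}_n$, on which $d_i=d$. Let $U'\subseteq U$ be generated by its elements $E_i,F_i,K_{\pm\al_i}$. Grade $U_{q^d}(\mf{gl}_n)$ by weights, and also by the \emph{level}, which is $0$ on $E_i,F_i$ and $\sum\la_k$ on $K_\la$, $\la\in\Z^n$. The part of level zero is $U'$. Embed the combined grading group in $\R$.

By \eqref{eq:FH} we may apply Lemma \ref{lem:in}. Let $H_0$ be the level zero subgroup of the group $H$ found there. Multiplying a numerator and a denominator by the same $K_\la$ shows that $H_0\subseteq\Frac U'$. Write a generator of $U'$ as $fg^{-1}$ as in the lemma, and divide $f$ and $g$ on the right by one term of $g$. All terms then lie in $H_0$. Hence $H_0$ generates $\Frac U'$.

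Modulo central elements $H$ is finitely generated abelian, and so is $H_0$. Thus $\Frac U'$ is generated by central elements of weight zero and a finite $q$-commuting family of weight vectors. These central elements remain central in $\Frac U$. The families for the various factors, together with the $K_\la$ for a basis of $\La$, $q$-commute and generate $\Frac U$ over its center. So $\Frac U$ has a chart. Now (i) follows from Lemma \ref{lem:mono} and Proposition \ref{prp:center}.

\subsection{The parameters}
Assume (iii) and let all $d_i=1$. A chart of $\Frac U$ is also a chart of $\F$. By Corollary \ref{cor:torus}(c) its lattice is isometric to $(M,\omega)$. Bring $\omega$ to skew normal form, with blocks $\left[\begin{smallmatrix}0&k_a\\-k_a&0\end{smallmatrix}\right]$, where $k_a>0$ and $1\le a\le N$. Then $\Frac U$ is the skew field of fractions of $\bigotimes_a\mathcal O_{q^{k_a}}(\K^2)$.

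By \eqref{eq:tri}, $\Delta$ is generated by $2(\Z^N)^*$ and the functionals $(\la,|\cdot|)$. Comparing Pfaffians gives
\[k_1\cdots k_N=[(\Z^N)^*:\Delta]=2^{N-s}.\]
On the other hand, $\Omega(a,c)\equiv(|a|,|c|)\pmod2$. So the sublattice
\[\{a\in\Z^N\mid(\La,|a|)\subseteq2\Z\}\oplus2(\Z^N)^*\]
pairs evenly with all of $M$. Its index is $2^{2s}$, so at most $s$ of the $k_a$ are odd. These two facts force $s$ of the $k_a$ to equal $1$ and the others to equal $2$. This gives \eqref{eq:main} and finishes the proof of Theorem~I.

\section{Appendix}

\subsection{Proof of Proposition \ref{prp:feigin}}
We follow Berenstein \cite{Be}. Put $F^a=F_{i_1}^{a_1}\cdots F_{i_m}^{a_m}$. The map $\psi_{\mathbf i}$ is the iterated twisted coproduct of $U^-$ \cite[1.2]{Lu}, followed by the projections $F_i\mapsto\delta_{i,i_k}t_k$ of the tensor factors. This coproduct is adjoint to the product, so
\begin{equation}\label{eq:psi}
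\psi_{\mathbf i}(y)=\sum_ac_a\langle y,F^a\rangle\,t^a,\qquad c_a=\prod_k\langle F_{i_k}^{a_k},F_{i_k}^{a_k}\rangle^{-1}\ne0 .
\end{equation}

Let $b_\mu$ be the highest weight vector of a finite-dimensional simple module $V(\mu)$. We claim that the $F^ab_\mu$ span $U^+b_{w\mu}$. Their span is $U^+$-stable, by induction on $m$, and it contains $b_{w\mu}$. For the converse write $w=s_{i_1}w'$. The space $U^+b_{w\mu}$ contains $b_{w'\mu}$, and it is stable under $F_{i_1}$ because $F_{i_1}b_{w\mu}=0$. By induction it contains all $F^ab_\mu$.

Taking $w=w_0$ and $\mu$ large, we see that the $F^a$ span $U^-$. So $\psi_{\mathbf i}$ is injective in this case, by \eqref{eq:psi}.

Now take $\mu=\rho$, and write $w\rho=w'\rho-k\al_{i_1}$ with $k>0$. Suppose that $F^ab$ is nonzero of weight $w\rho$. Then $w'\rho+(a_1-k)\al_{i_1}$ is a weight of $U^+b_{w'\rho}$, so $a_1\ge k$. Since $w'\rho$ is the top of its $\al_{i_1}$-string, $a_1=k$. By induction, exactly one $a$ satisfies $\langle z_w,F^a\rangle\ne0$. Hence $\psi_{\mathbf i}(z_w)$ is a nonzero multiple of $t^a$.

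By \eqref{eq:form} and \eqref{eq:psi}, $\psi_{\mathbf i}(\partial_{i_1}^+z_w)$ is a nonzero multiple of $t_1^{-1}t^a$. So the skew field generated by the image contains $t_1$. It then contains the elements $\psi_{\mathbf i}(F_i)-\delta_{i,i_1}t_1$, which are the images of the $F_i$ for the word $(i_2,\ldots,i_m)$. By induction it contains all $t_k$.

Finally, let $y\in U^-$ have degree $2\rho+\al_i$. Then $yb=0$, so \eqref{eq:comm} gives $q_i^2\partial_i^+(y)b=\partial_i^-(y)b$. By \eqref{eq:form} this says that $\langle F_iz,y\rangle=\langle zF_i,y\rangle$. Hence $F_iz=zF_i$. \qed

\begin{thebibliography}{Pa2}
\bibitem[AD]{AD} J. Alev, F. Dumas, \emph{Sur le corps des fractions de certaines alg\`ebres quantiques}, J. Algebra 170 (1994), 229--265.
\bibitem[Ar]{Ar} V. A. Artamonov, \emph{Valuations on quantum fields}, Comm. Algebra 29 (2001).
\bibitem[Be]{Be} A. Berenstein, \emph{Group-like elements in quantum groups and Feigin's conjecture}, arXiv:q-alg/9605016.
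\bibitem[BG]{BG} K. A. Brown, K. R. Goodearl, \emph{Lectures on algebraic quantum groups}, Birkh\"auser, 2002.
\bibitem[Ca]{Ca} P. Caldero, \emph{On the Gelfand-Kirillov conjecture for quantum algebras}, Proc. Amer. Math. Soc. 128 (2000), 943--951.
\bibitem[CS]{CS} J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc, \emph{La descente sur les vari\'et\'es rationnelles, II}, Duke Math. J. 54 (1987).
\bibitem[Fa]{Fa} D. R. Farkas, \emph{Reflection groups and multiplicative invariants}, Rocky Mountain J. Math. 16 (1986).
\bibitem[FM]{FM} F. Fauquant-Millet, \emph{Quantification de la localisation de Dixmier de $U(sl_{n+1}(\C))$}, J. Algebra 218 (1999).
\bibitem[FH]{FH} V. Futorny, J. T. Hartwig, \emph{Solution of a $q$-difference Noether problem and the quantum Gelfand-Kirillov conjecture for $\mf{gl}_N$}, Math. Z. 276 (2014); arXiv:1111.6044.
\bibitem[Ga]{Ga} B. Gavrish, \emph{The Gelfand-Kirillov problem for reductive Lie algebras}, arXiv:2612.49999.
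\bibitem[GK]{GK} I. M. Gelfand, A. A. Kirillov, \emph{Sur les corps li\'es aux alg\`ebres enveloppantes des alg\`ebres de Lie}, Publ. Math. IH\'ES 31 (1966).
\bibitem[Ha]{Ha} J. T. Hartwig, \emph{The $q$-difference Noether problem for complex reflection groups and quantum OGZ algebras}, arXiv:1512.09234.
\bibitem[Hs]{Hs} K. Hasegawa, \emph{Quantizing the B\"acklund transformations of Painlev\'e equations and the quantum discrete Painlev\'e VI equation}, Adv. Stud. Pure Math. 61 (2011).
\bibitem[IM]{IM} K. Iohara, F. Malikov, \emph{Rings of skew polynomials and Gel'fand-Kirillov conjecture for quantum groups}, Comm. Math. Phys. 164 (1994).
\bibitem[Ip]{Ip} I. C. H. Ip, \emph{Cluster realization of $U_q(\g)$ and factorizations of the universal $R$-matrix}, Selecta Math. 24 (2018).
\bibitem[Ja]{Ja} J. C. Jantzen, \emph{Lectures on quantum groups}, Amer. Math. Soc., 1996.
\bibitem[Jo]{Jo} A. Joseph, \emph{Sur une conjecture de Feigin}, C. R. Acad. Sci. Paris 320 (1995).
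\bibitem[Ku]{Ku} G. Kuroki, \emph{Quantum groups and quantization of Weyl group symmetries of Painlev\'e systems}, arXiv:0808.2604.
\bibitem[La]{La} S. Lang, \emph{Integral points on curves}, Publ. Math. IH\'ES 6 (1960).
\bibitem[Lu]{Lu} G. Lusztig, \emph{Introduction to quantum groups}, Birkh\"auser, 1993.
\bibitem[Ma]{Ma} Yu. I. Manin, \emph{Cubic forms}, 2nd ed., North-Holland, 1986.
\bibitem[Pa1]{Pa1} A. N. Panov, \emph{Skew fields of twisted rational functions and the skew field of rational functions on $GL_q(n,K)$}, St. Petersburg Math. J. 7 (1996).
\bibitem[Pa2]{Pa2} A. N. Panov, \emph{Fields of fractions of quantum solvable algebras}, J. Algebra 236 (2001).
\bibitem[Pr]{Pr} A. Premet, \emph{Modular Lie algebras and the Gelfand-Kirillov conjecture}, Invent. Math. 181 (2010).
\bibitem[SS]{SS} G. Schrader, A. Shapiro, \emph{A cluster realization of $U_q(\mf{sl}_n)$ from quantum character varieties}, Invent. Math. 216 (2019).
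\bibitem[Sh]{Sh} L. Shen, \emph{Cluster nature of quantum groups}, arXiv:2209.06258.
\bibitem[VY]{VY} C. Voigt, R. Yuncken, \emph{Complex semisimple quantum groups and representation theory}, Lecture Notes in Math. 2264, Springer, 2020.
\end{thebibliography}

\end{document}
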